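# An asymptotic solution of the Holroyd–Talbot and Borg conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borg's uniform version of Chvátal's conjecture says that if every maximal set of a downset has size at least $2r$, then some largest intersecting family of its $r$-sets is a star. For the independent sets of a graph this is the Holroyd–Talbot conjecture. The best previous general result required maximal sets of size $Cr\log r$. We prove that size $(2+o(1))r$ suffices, which is asymptotically best possible. In this range stars are the only extremal families, and a stability inequality of optimal order holds.

## 1. Introduction

A *complex* is a nonempty downset $\mathcal D\subseteq 2^V$, where $V$ is finite. Write $\mathcal D^{(s)}$ for its family of $s$-sets and $\mu(\mathcal D)$ for the least size of a maximal member. A family is *intersecting* if any two members, possibly equal, meet. Put $\mathcal S_v=\{X:v\in X\}$. The *stars* of a family $\mathcal H$ are the families $\mathcal H\cap\mathcal S_v$. For a weight function $w$, put $w(\mathcal H)=\sum_{X\in\mathcal H}w(X)$.

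Chvátal conjectured that every complex has a star among its largest intersecting subfamilies. Chang, Liu and Liu [3] recently proved this, together with Kleitman's strengthening for decreasing weights. Keevash [10] then proved Kahn's stronger flow conjecture, and Ellis, Filmus and Friedgut [4] gave a short spectral proof of Chvátal's conjecture.

These results do not apply to a single level $\mathcal D^{(r)}$, whose indicator is not decreasing. The natural common extension of Chvátal's conjecture and the Erdős–Ko–Rado theorem is the following.

**Conjecture (Borg [2]).** If $\mu(\mathcal D)\ge 2r$, then some largest intersecting subfamily of $\mathcal D^{(r)}$ is a star. The same holds for any union of the levels $1,\dots,r$.

The single-level statement for the independent sets of a graph is the earlier conjecture of Holroyd and Talbot [8]. Hurlbert [9] surveys the many special classes for which it is known. For general complexes, Borg [2] proved the conclusion when $\mu(\mathcal D)\ge Cr^3$. The best previous bound is $\mu(\mathcal D)\ge Cr\log r$, due to Kupavskii [11]. We obtain a linear bound with the optimal leading constant.

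**Theorem 1.** There is an absolute constant $C_0$ with the following property. Let $r\ge2$ and let $\mathcal D$ be a complex with
$$\mu(\mathcal D)\ge 2r+C_0\,(r^3\log r)^{1/4}.$$
Then every largest intersecting subfamily of $\mathcal D^{(r)}$ is a star. The same holds for any nonempty union of the levels $1,\dots,r$.

In particular, the conclusion of the Holroyd–Talbot conjecture holds for every graph whenever $r\le(\frac12-o(1))\mu$. The constant $2$ cannot be lowered, as the subsets of a $(2r-1)$-set show. We do not settle the remaining window $2r\le\mu<2r+C_0(r^3\log r)^{1/4}$, nor Borg's extension to $t$-intersecting families with $t\ge2$.

Theorem 1 follows from a weighted stability theorem.

**Theorem 2.** There are absolute constants $C,c>0$ with the following property. Let $r\ge2$ and $g$ be integers with $C(r^3\log r)^{1/4}\le g\le r$. Let
$$\omega=\sum_k t_k\,1_{\mathcal D_k^{(s_k)}}$$
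be a finite sum, where $t_k>0$, $1\le s_k\le r$, and the $\mathcal D_k\subseteq2^V$ are complexes with $\mu(\mathcal D_k)\ge2r+g$. Then for every intersecting $\mathcal I\subseteq 2^V$ there is a vertex $v$ with
$$\omega(\mathcal I)+c\,\frac gr\,\omega(\mathcal I\setminus\mathcal S_v)\le\max_u\omega(\mathcal S_u).$$

**Remarks.**

1. *The factor $g/r$ has the right order.* Take all $r$-subsets of $[n]$, where $n=2r+g$, and let $\mathcal I$ consist of those containing at least two of $1,2,3$. It is smaller than a star by $\frac g{r-1}\binom{n-3}{r-2}$, and every vertex is missed by at least $\binom{n-3}{r-2}$ of its members.

2. *Kleitman's conjecture holds level by level.* By Theorem 2 and the minimax theorem, each intersecting $\mathcal I$ has a probability vector $\lambda$ on $V$ such that $|\mathcal I\cap\mathcal D^{(s)}|\le\sum_v\lambda_v|\mathcal S_v\cap\mathcal D^{(s)}|$, simultaneously for all $1\le s\le r$ and all $\mathcal D$ with $\mu(\mathcal D)\ge 2r+g$.

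3. *Chvátal's conjecture is a limiting case of Theorem 1.* Given a complex $\mathcal E$, take $q=|\mathcal E|$ new disjoint sets $K_j$ of size $d=(2+o(1))r$. Let $\mathcal D$ consist of all $S\cup Y$ with $S\in\mathcal E$ and $Y$ inside some $K_j$. As $r\to\infty$, each $S\in\mathcal E$ is the trace of $(1+o(1))q\binom dr$ members of $\mathcal D^{(r)}$, and a new vertex lies in asymptotically at most that many.

**Method.** We set aside a sparse random set $R$ of vertices. Counting $r$-sets by their trace outside $R$ gives a weight which, after a negligible correction, is decreasing with room to spare. The part of each set inside $R$ can be replaced by a uniformly random subset of $R$ (Lemma 4). For each value of that subset we apply the spectral inequality of [3], and the spare room gives a gain that exceeds all the errors. Families extremely close to a star are handled by an expansion inequality (Lemma 5).

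**Fourier tools.** We write $\mathbb P(\mathcal F)$ for the uniform measure of a family in its ambient cube. Let $\chi_T(x)=(-1)^{|T\cap x|}$ and $\widehat f(T)=\mathbb E[f\chi_T]$. We identify families with their indicators and put
$$W(\mathcal F)=\sum_{|T|\ge3}\widehat{\mathcal F}(T)^2 .$$
Logarithms are natural. Apart from Chernoff's bounds, we use two results without proof.

* **Hypercontractivity [1].** For $q\ge2$ and real $f$, we have $\|f\|_q^2\le\sum_T(q-1)^{|T|}\widehat f(T)^2$.
* **The FKN theorem [7].** There is an absolute $K$ such that every $h:2^V\to\{\pm1\}$ differs from one of the functions $\pm1,\pm\chi_{\{i\}}$ on a set of measure at most $K\sum_{|T|\ge2}\widehat h(T)^2$.

For earlier use of FKN-type theorems on intersecting families, see Friedgut [6].

## 2. Levels of a complex

For a family $\mathcal H$, write
$$\mathcal H/v=\{X\setminus\{v\}:v\in X\in\mathcal H\},\qquad \mathcal H-v=\{X\in\mathcal H:v\notin X\}.$$
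If $\mu(\mathcal D)\ge d$, then $\mathcal D-v$ is a complex with $\mu\ge d-1$, and so is $\mathcal D/v$ unless it is empty. We write $X+v$ for $X\cup\{v\}$.

Parts (a) and (b) below are standard [2, 11]. Inducting on a vertex chosen as in (c) is an idea of Feder and Mihail [5].

**Lemma 3.** Let $\mu(\mathcal D)\ge d\ge s\ge1$.

(a) $|\mathcal D^{(s-1)}|\le\frac{s}{d-s+1}|\mathcal D^{(s)}|$.

(b) Each vertex lies in at most a fraction $s/d$ of the members of $\mathcal D^{(s)}$.

(c) Let $\mathcal A\subseteq\mathcal D^{(s)}$ have density $\alpha$. There is $v$ with $\mathcal D/v\neq\emptyset$ such that the density $\alpha_1$ of $\mathcal A/v$ in $(\mathcal D/v)^{(s-1)}$ and the density $\alpha_0$ of $\mathcal A-v$ in $(\mathcal D-v)^{(s)}$ satisfy
$$\alpha_0\le\alpha_1,\qquad \alpha\le p\alpha_1+(1-p)\alpha_0\quad\text{for all }p\in[s/d,1].$$
Here $\alpha_0=0$ if $(\mathcal D-v)^{(s)}$ is empty.

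*Proof.* (a) Each $(s-1)$-set in $\mathcal D$ lies in at least $d-s+1$ members of $\mathcal D^{(s)}$. Now double count.

(b) We may assume $s<d$ and $\mathcal D/v\ne\emptyset$. By (a),
$$|(\mathcal D-v)^{(s)}|\ge|(\mathcal D/v)^{(s)}|\ge\tfrac{d-s}{s}|(\mathcal D/v)^{(s-1)}|.$$

(c) We have $\sum_v|\mathcal A\cap\mathcal S_v|=s|\mathcal A|=\alpha\sum_v|\mathcal D^{(s)}\cap\mathcal S_v|$. So some $v$ with $\mathcal D/v\ne\emptyset$ has $\alpha_1\ge\alpha$, and hence $\alpha_0\le\alpha$. By (b), $\alpha=p'\alpha_1+(1-p')\alpha_0$ for some $p'\le s/d$. ∎

Let $\tau(d,s)=\Pr(\mathrm{Bin}(d,\frac12)\ge s)$.

**Lemma 4 (comparison with the cube).** Let $\mu(\mathcal D)\ge d\ge s\ge0$. If an upset $\mathcal F\subseteq2^V$ contains a fraction $\alpha$ of $\mathcal D^{(s)}$, then $\mathbb P(\mathcal F)\ge\alpha\,\tau(d,s)$.

*Proof.* We induct on $d$. The case $s=0$ is trivial. Otherwise choose $v$ by Lemma 3(c) for $\mathcal F\cap\mathcal D^{(s)}$. Induction for the upsets $\mathcal F/v$ and $\mathcal F-v$ on $V\setminus\{v\}$ gives
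$$\mathbb P(\mathcal F)\ge\tfrac12\alpha_1\tau(d-1,s-1)+\tfrac12\alpha_0\tau(d-1,s).$$
If $s=d$, the second term is zero and needs no induction.

The right side equals $\tau(d,s)(p\alpha_1+(1-p)\alpha_0)$, where $p$ is the probability that the first of $d$ fair bits is $1$, given that at least $s$ of them are. By symmetry $p\ge s/d$, so Lemma 3(c) finishes the proof. ∎

**Lemma 5 (expansion).** Let $a,b,g\ge0$ be integers, and let $0<\theta\le1$ satisfy $\theta(b+g)\ge b$. Suppose $\mu(\mathcal D),\mu(\mathcal E)\ge a+b+g$. If $\mathcal A\subseteq\mathcal D^{(a)}$ has density $\alpha$, then at least a fraction $\alpha^\theta$ of the members of $\mathcal E^{(b)}$ are disjoint from some member of $\mathcal A$.

*Proof.* We induct on $a+b$. The condition on $\theta$ persists when $b$ decreases. The claim is trivial if $a$, $b$ or $\alpha$ is zero. Otherwise put $d=a+b+g$, $p=a/d$ and $q=b/d$, and choose $v$ by Lemma 3(c).

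Among the members of $\mathcal E^{(b)}$ avoiding $v$, the fraction in question is at least $\alpha_1^\theta$, by induction for $\mathcal D/v$ and $\mathcal E-v$. Among those containing $v$, if any, it is at least $\alpha_0^\theta$, by induction for $\mathcal D-v$ and $\mathcal E/v$. By Lemma 3(b) and $\alpha_1\ge\alpha_0$, the overall fraction is at least $(1-q)\alpha_1^\theta+q\alpha_0^\theta$.

Putting $x=(\alpha_0/\alpha_1)^\theta$, it now suffices to show that
$$1-q+qx\ge\bigl(p+(1-p)x^{1/\theta}\bigr)^\theta\qquad(0\le x\le1).$$
The right side is the $\ell_{1/\theta}$-norm of $(p^\theta,(1-p)^\theta x)$, so it is convex in $x$. Equality holds at $x=1$. At $x=0$, Bernoulli's inequality gives
$$p^\theta\le1-\theta(1-p)=1-\theta(b+g)/d\le1-q.\qquad∎$$

## 3. A spectral inequality with a gain

Call $w:2^U\to[0,\infty)$ *$z$-decreasing* if $w(S+i)\le z\,w(S)$ whenever $i\notin S$. For an upset $\mathcal F\subseteq2^U$, let $\mathcal F^*=\{S:U\setminus S\notin\mathcal F\}$.

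Inequality (1) below is a form of the Chang–Liu–Liu inequality [3]. We prove it in the trace language of [10, 4]. The additional point is the gain on Fourier sets of size at least three.

**Lemma 6.** Let $0\le\varepsilon\le1$. Let $w$ be $(1-\varepsilon/4)$-decreasing, with $w(\mathcal S_i)\le N$ for all $i\in U$. For every upset $\mathcal F\subseteq2^U$, with $\pi=\mathbb P(\mathcal F)$,
$$(1-\pi)^2w(\mathcal F)+\pi^2w(\mathcal F^*)\le2N\Bigl(\pi(1-\pi)-\frac{\varepsilon}{17}W(\mathcal F)\Bigr).$$
In particular, $w(\mathcal F)\le6N\pi$ if $\pi\le2/3$.

*Proof.* Let $\mathcal E\subseteq2^U$ be a downset and $L=\operatorname{span}\{\chi_S:S\in\mathcal E\}$. Let $\Phi:L\to L$ be multiplication by $1_{\mathcal F}-\pi$ followed by orthogonal projection. In the basis of characters, $\Phi$ is symmetric, with zero diagonal and off-diagonal entries $\widehat{\mathcal F}(S\triangle S')$.

For $S\in\mathcal E$, the functions $x\mapsto1_{\{S\subseteq x\}}$ and $x\mapsto1_{\{S\cap x=\emptyset\}}$ depend only on $x\cap S$, so they lie in $L$. If $S\in\mathcal F$, the first is an eigenvector of $\Phi$ with eigenvalue $1-\pi$. If $S\in\mathcal F^*$, the second is an eigenvector with eigenvalue $-\pi$. Each of these two systems is linearly independent by triangularity, and the two eigenvalues differ. Hence
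$$(1-\pi)^2|\mathcal F\cap\mathcal E|+\pi^2|\mathcal F^*\cap\mathcal E|\le\operatorname{Tr}\Phi^2=\sum_{T\ne\emptyset}\widehat{\mathcal F}(T)^2\,|\{S\in\mathcal E:S\triangle T\in\mathcal E\}|.$$
Apply this to $\mathcal E=\{w>t\}$ and integrate over $t\ge0$. With $\rho(T)=\sum_S\min\{w(S),w(S\triangle T)\}$, we get
$$(1-\pi)^2w(\mathcal F)+\pi^2w(\mathcal F^*)\le\sum_{T\ne\emptyset}\widehat{\mathcal F}(T)^2\rho(T).\tag{1}$$

If $i\in T$, exactly one of $S$ and $S\triangle T$ contains $i$. So $\rho(T)\le2w(\mathcal S_i)\le2N$.

If $|T|\ge3$, fix a triple $J\subseteq T$ and put $\sigma_j=\sum_{|S\cap J|=j}w(S)$. Exactly one of $S$ and $S\triangle T$ contains at least two points of $J$, so $\rho(T)\le2(\sigma_2+\sigma_3)$. The hypothesis on $w$ gives $\sigma_1\ge(1+\varepsilon/4)\sigma_2$ and $\sigma_2\ge3\sigma_3$. Averaging the three stars centred in $J$,
$$N\ge\tfrac13\sigma_1+\tfrac23\sigma_2+\sigma_3\ge\bigl(1+\tfrac\varepsilon{12}\bigr)\sigma_2+\sigma_3\ge\bigl(1+\tfrac\varepsilon{16}\bigr)(\sigma_2+\sigma_3).$$
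Thus $\rho(T)\le2N(1-\varepsilon/17)$. Substitute these bounds in (1) and use $\sum_{T\neq\emptyset}\widehat{\mathcal F}(T)^2=\pi(1-\pi)$. ∎

## 4. Proof of Theorem 2: setup and families very close to a star

Put $\varepsilon=g/r$, $d=2r+g$ and $M=\max_u\omega(\mathcal S_u)$. The hypothesis reads
$$\varepsilon\le1,\qquad\varepsilon^4r\ge C^4\log r.\tag{2}$$
We take $C$ sufficiently large. In Sections 4 and 5, $o(1)$ denotes a quantity bounded in absolute value by a function of $C$ alone that tends to $0$ as $C\to\infty$. For example, (2) gives $1/r=o(\varepsilon)$.

Extend $\mathcal I$ to a maximal intersecting family $\mathcal B\subseteq2^V$. Then $\mathcal B$ is an upset containing exactly one set from each complementary pair. Choose $v$ minimising $\eta=\mathbb P(\mathcal B\triangle\mathcal S_v)$, and put
$$\mathcal A=\mathcal B\setminus\mathcal S_v,\qquad\mathcal G=\{X:X\setminus\{v\}\in\mathcal B\}.$$
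Then $\mathcal A\subseteq\mathcal G\subseteq\mathcal B$. The family $\mathcal G$ is an upset, and $\mathbb P(\mathcal G)=2\mathbb P(\mathcal A)=\eta$. In particular $\eta\le\frac12$.

The function $h=2\cdot1_{\mathcal B}-1$ changes sign under complementation, so its Fourier coefficients of even degree vanish. It is at distance at least $\eta$ from each $-\chi_{\{i\}}$. Being balanced and increasing, it is at distance at least $\frac12$ from $\pm1$ and from each $\chi_{\{i\}}$. The FKN theorem therefore gives an absolute $\kappa\in(0,1]$ with
$$W(\mathcal B)\ge\kappa\eta.\tag{3}$$

It suffices to prove
$$\omega(\mathcal B)+\frac{\kappa\varepsilon}{100}\,\omega(\mathcal A)\le M.\tag{4}$$
This is trivial if $\omega(\mathcal A)=0$. So assume $\omega(\mathcal A)>0$. Then $\eta>0$, and we can fix $A_0\in\mathcal A$ with $|A_0|\le r$. Every member of $\mathcal B$ meets $A_0$, so $\omega(\mathcal B)\le rM$.

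**Proof of (4) when $\eta\le r^{-10/\varepsilon}$.** Choose $u\in A_0$ with $\omega(\mathcal A\cap\mathcal S_u)\ge\omega(\mathcal A)/r$. Since $\omega(\mathcal S_u)\le M$, there is an index $k$ for which
$$\mathcal A'=(\mathcal A\cap\mathcal D_k^{(s_k)})/u$$
has density $\alpha\ge\omega(\mathcal A)/(rM)$ in $(\mathcal D_k/u)^{(s_k-1)}$.

The upset $\mathcal G/u$ contains $\mathcal A'$ and has measure at most $2\eta$. Since $\tau(d-1,s_k-1)\ge\frac12$, Lemma 4 gives $\alpha\le4\eta$. Thus $\omega(\mathcal A)\le4r\eta M\le M/4$. If $\omega(\mathcal S_v)\le M/2$, then $\omega(\mathcal B)+\omega(\mathcal A)\le M$ and we are done.

Suppose instead that $\omega(\mathcal S_v)>M/2$. For each $j$ with $\mathcal D_j/v\neq\emptyset$, put $\mathcal E=(\mathcal D_j/v)-u$. Then
$$\mu(\mathcal E)\ge d-2\ge(s_k-1)+(s_j-1)+g.$$
By Lemma 3(b), $\mathcal E^{(s_j-1)}$ contains at least half of $(\mathcal D_j/v)^{(s_j-1)}$. Apply Lemma 5 with $\theta=1/(1+\varepsilon)$. At least a fraction $\alpha^\theta$ of the sets $Y\in\mathcal E^{(s_j-1)}$ are disjoint from some $X\in\mathcal A'$. For these, $Y+v$ is disjoint from $X+u\in\mathcal B$, so $Y+v\notin\mathcal B$.

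Sum over $j$ with weights $t_j$, and use $1-\theta\ge\varepsilon/2$:
$$\omega(\mathcal S_v\setminus\mathcal B)\ge\frac{\alpha^\theta M}4\ge\frac{\omega(\mathcal A)}{4r}(4\eta)^{-\varepsilon/2}\ge\frac{r^4}{8}\,\omega(\mathcal A)\ge2\omega(\mathcal A).$$
Hence $\omega(\mathcal B)+\omega(\mathcal A)\le\omega(\mathcal S_v)\le M$, which implies (4). ∎

## 5. Proof of Theorem 2: the main case

We now prove (4) when $\eta>r^{-10/\varepsilon}$. We will gain a constant multiple of $\varepsilon\eta M$, and every error will be $o(\varepsilon\eta M)$.

### Step 1. Parameters

Put
$$\xi=\frac{\eta}{r^4},\qquad \nu=\frac{200}{\varepsilon^2}\log\frac1\xi,\qquad \delta=\frac\nu r,\qquad z=1-\frac\varepsilon4,$$
$$\ell=\lceil(1+\varepsilon/8)\nu\rceil,\qquad m=\lfloor(2+3\varepsilon/4)\nu\rfloor.$$
We have $\log(1/\xi)\le14\varepsilon^{-1}\log r$ and $\sqrt\eta\,\log(1/\xi)\le5\log r$. Therefore
$$\delta\le\frac{2800\log r}{\varepsilon^3r},\qquad\delta\sqrt\eta\le\frac{1000\log r}{\varepsilon^2r}.$$
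By (2),
$$\delta=o(\varepsilon),\qquad\delta^2\eta=o(\varepsilon^4),\qquad\delta\eta\le r^{-1/3}.\tag{5}$$
Since $\varepsilon\nu\ge800\log r$, we also have
$$z(m-\ell)\ge(1+7\varepsilon/32)\nu-2\ge\ell.\tag{6}$$
Both $(d-1)\delta-m$ and $m/2-\ell$ are at least $\varepsilon\nu/5$, and both $(d-1)\delta$ and $m$ are at most $3\nu$. As $\xi=e^{-\varepsilon^2\nu/200}$, Chernoff's bounds give
$$\Pr(\mathrm{Bin}(r,\delta)\ge\ell)\le\xi,\qquad\Pr(\mathrm{Bin}(d-1,\delta)<m)\le\xi,\qquad\tau(m,\ell)\ge1-\xi.\tag{7}$$

### Step 2. Choosing the set $R$

Put $Z=A_0+v$, so $|Z|\le r+1$. Let $R$ contain each vertex other than $v$ independently with probability $\delta$, and put $U=V\setminus R$. Let $\mathcal D_k'$ consist of all subsets of those $K\in\mathcal D_k$ with $|K\cap R|\ge m$.

Call a pair $(k,A)$ with $A\in\mathcal D_k^{(s_k)}$ *regular* if
$$A\in\mathcal D'_k,\qquad|A\cap R|\le\ell,\qquad A\cap Z\cap U\ne\emptyset.$$
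Let $\omega'(A)$ be the sum of $t_k$ over the regular pairs $(k,A)$. Consider four nonnegative random variables:
$$Q_1=\omega(\mathcal B)-\omega'(\mathcal B),\qquad Q_2=\sum_{u\in Z}\sum_kt_k\sum_{\substack{X\in\mathcal D_k,\ u\in X\\|X|\le s_k,\ |X\cap R|=\ell}}z^{|X|-s_k},$$
$$Q_3=\sum_{\emptyset\ne T\subseteq R}\delta^{-|T|}\widehat{\mathcal G}(T)^2,\qquad Q_4=\sum_{|T|\ge3,\ |T\cap U|\le2}\widehat{\mathcal B}(T)^2.$$

By (7), each of the first two regularity conditions fails with probability at most $\xi$. The third always holds if $v\in A$, and fails with probability at most $\delta$ if $A\in\mathcal A$. So $\mathbb EQ_1\le2\xi rM+\delta\omega(\mathcal A)$.

By Lemma 3(a) for $\mathcal D_k/u$, the number of members of $\mathcal D_k$ of size $s_k-i$ containing $u$ is at most $(1+\varepsilon)^{-i}|\mathcal D_k^{(s_k)}\cap\mathcal S_u|$. Since $(1+\varepsilon)^{-1}\le z$, (7) gives $\mathbb EQ_2\le(r+1)r\xi M$.

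Parseval's identity gives $\mathbb EQ_3\le\eta$. Considering three fixed elements of each $T$ gives $\mathbb EQ_4\le3\delta W(\mathcal B)$.

By Markov's inequality, we can fix $R$ so that each $Q_i$ is at most five times its expectation. Then
$$Q_1\le5\delta\omega(\mathcal A)+o(\varepsilon\eta M),\quad Q_2=o(\varepsilon\eta M),\quad Q_3\le5\eta,\quad Q_4\le15\delta W(\mathcal B).\tag{8}$$

### Step 3. A $z$-decreasing weight on $2^U$

For $S\subseteq U$, let $\mathcal D_{k,S}=\{Y\subseteq R:S\cup Y\in\mathcal D_k'\}$. This family is either empty or a complex with $\mu\ge m$, and it shrinks as $S$ grows. Writing $j=s_k-|S|$, define
$$w_k(S)=\begin{cases}0,&j<0,\\ |\mathcal D_{k,S}^{(j)}|,&0\le j\le\ell,\\ z^{\ell-j}\,|\mathcal D_{k,S}^{(\ell)}|,&j\ge\ell.\end{cases}$$
This weight is $z$-decreasing. The required inequality is immediate when $j\le0$ or $j>\ell$. When $1\le j\le\ell$, Lemma 3(a) and (6) give
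$$w_k(S+i)\le|\mathcal D_{k,S}^{(j-1)}|\le\frac{\ell}{m-\ell}\,w_k(S)\le z\,w_k(S).$$

Next we lower the weight on sets missing $Z$. Put $\widetilde w_k(S)=w_k(S)$ if $S\cap Z\ne\emptyset$, and otherwise put
$$\widetilde w_k(S)=z^{-1}\max_{u\in Z\cap U}w_k(S+u).$$
Then $\widetilde w_k\le w_k$, and $\widetilde w_k$ is still $z$-decreasing. Indeed, if $S\cap Z=\emptyset$, the inequality $\widetilde w_k(S+i)\le z\widetilde w_k(S)$ holds by definition for $i\in Z$, and holds term by term in the maximum for $i\notin Z$.

Let $w=\sum_kt_k\widetilde w_k$. We claim that
$$w(\mathcal S_i)\le N:=M+3Q_2=M+o(\varepsilon\eta M)\qquad\text{for all }i\in U.\tag{9}$$
The terms with $i\in S$ and $s_k-|S|\le\ell$ contribute at most $\omega(\mathcal S_i)\le M$, because $w_k(S)$ then counts members of $\mathcal D_k^{(s_k)}$ with trace $S$ on $U$. The terms with $s_k-|S|>\ell$ contribute at most
$$\sum_kt_k\sum_{s_k-|S|>\ell}\widetilde w_k(S)\le(1+z^{-1})\sum_{u\in Z\cap U}\sum_kt_k\sum_{\substack{S\ni u\\ s_k-|S|\ge\ell}}w_k(S)\le3Q_2.$$
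This proves (9).

### Step 4. Comparing $\omega$ with $w$

Let $y$ be a uniformly random subset of $R$, and put $\bar y=R\setminus y$. Expectations are now over $y$. For an upset $\mathcal F\subseteq2^V$, write $\mathcal F_y=\{S\subseteq U:S\cup y\in\mathcal F\}$.

Fix $k$ and a set $S\subseteq U$ meeting $Z$ with $0\le s_k-|S|\le\ell$. If $\mathcal D_{k,S}$ is nonempty, apply Lemma 4 to it and the upset $\{Y\subseteq R:S\cup Y\in\mathcal F\}$. By (7), the number of regular pairs $(k,A)$ with $A\in\mathcal F$ and $A\cap U=S$ is at most
$$(1-\xi)^{-1}\,\widetilde w_k(S)\Pr(S\in\mathcal F_y).$$
The sets meeting $Z$ have total $w$-weight at most $(r+1)N$. Summing over $k$ and $S$ therefore gives
$$(1-\xi)\,\omega'(\mathcal F)\le\mathbb E\min\{w(\mathcal F_y),(r+1)N\}.\tag{10}$$

Put $\eta_y=\mathbb P(\mathcal G_y)$ and $H(y)=2\mathbb P(\mathcal B_y)-1$. Thus $\mathbb E\eta_y=\eta$. Since $\mathcal B$ contains exactly one set from each complementary pair,
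$$(\mathcal B_y)^*=\mathcal B_{\bar y},\qquad\mathbb P(\mathcal B_y)=\tfrac12\eta_y+\tfrac12(1-\eta_{\bar y}).$$
The second identity comes from splitting according to whether $v\in S$. Hence
$$H(y)=\eta_y-\eta_{\bar y}=2\sum_{T\subseteq R,\ |T|\text{ odd}}\widehat{\mathcal G}(T)\chi_T(y).$$
As $15\delta\le1$, hypercontractivity and (8) give $\|H\|_{16}^2\le60\delta Q_3\le300\delta\eta$.

Let $\Gamma$ be the event $|H|\le\frac13$. By (5) and Markov's inequality,
$$\mathbb EH^4\le(300\delta\eta)^2=o(\varepsilon^4\eta),\qquad\Pr(\Gamma^c)\le(2700\delta\eta)^8=o(\varepsilon\eta/r).\tag{11}$$
For the last estimate we used $(\delta\eta)^8\le\eta r^{-7/3}$.

Combine (8), (10) and (11), noting that $\xi\omega(\mathcal B)\le\xi rM=o(\varepsilon\eta M)$. For every upset $\mathcal F\subseteq\mathcal B$ we obtain
$$\omega(\mathcal F)\le\mathbb E[w(\mathcal F_y)1_\Gamma]+5\delta\omega(\mathcal A)+o(\varepsilon\eta M).\tag{12}$$

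### Step 5. Applying the spectral inequality

On $\Gamma$ we have $\eta_y\le\mathbb P(\mathcal B_y)\le\frac23$. So Lemma 6 and (9) give
$$w(\mathcal G_y)\le6N\eta_y,\qquad w(\mathcal B_y)\le4N\qquad\text{on }\Gamma.\tag{13}$$
Apply (12) to $\mathcal G\supseteq\mathcal A$. This gives $(1-5\delta)\omega(\mathcal A)\le(6+o(1))\eta M$, so
$$\omega(\mathcal A)\le7\eta M.\tag{14}$$
In particular $5\delta\omega(\mathcal A)=o(\varepsilon\eta M)$.

Put $\Delta(y)=w(\mathcal B_y)-N$. Applying (12) to $\mathcal B$ gives
$$\omega(\mathcal B)\le M+\mathbb E[\Delta1_\Gamma]+o(\varepsilon\eta M).\tag{15}$$

It remains to bound $\mathbb E[\Delta1_\Gamma]$. For every $y$, Lemma 6 applied to $\mathcal B_y$ gives
$$(1-H)^2w(\mathcal B_y)+(1+H)^2w(\mathcal B_{\bar y})\le2N-\tfrac{8}{17}\varepsilon N\,W(\mathcal B_y).$$
Since $H(\bar y)=-H(y)$, the two terms on the left have the same mean, and $\mathbb E(1-H)^2\ge1$. By Parseval's identity in $y$, together with (3) and (8),
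$$\mathbb E\,W(\mathcal B_y)=\sum_{|T\cap U|\ge3}\widehat{\mathcal B}(T)^2=W(\mathcal B)-Q_4\ge(1-15\delta)\kappa\eta.$$
Therefore $\mathbb E[(1-H)^2\Delta]\le-(\frac4{17}-o(1))\kappa\varepsilon\eta N$. As $(1-H)^2\Delta\ge-4N$ everywhere, (11) yields
$$\mathbb E[(1-H)^2\Delta\,1_\Gamma]\le-\tfrac15\kappa\varepsilon\eta N.\tag{16}$$

Finally we remove the factor $(1-H)^2$. Write $\Delta_+=\max(\Delta,0)$. Every member of $\mathcal B_y$ contains $v$ or lies in $\mathcal G_y$. So (9) and (13) give
$$\Delta_+\le6N\eta_y,\qquad|\Delta|\le3N\qquad\text{on }\Gamma.$$
Put $\gamma=\kappa\varepsilon/360$. We have $|H|\le\gamma+H^4/\gamma^3$ and $|\Delta|=2\Delta_+-\Delta$. Thus on $\Gamma$,
$$\Delta\le(1-H)^2\Delta+3|H||\Delta|\le(1-H)^2\Delta+3\gamma(2\Delta_+-\Delta)+9NH^4/\gamma^3.$$
Multiply by $1_\Gamma$, take expectations, and use (11) and (16):
$$(1+3\gamma)\,\mathbb E[\Delta1_\Gamma]\le-\tfrac15\kappa\varepsilon\eta N+36\gamma\eta N+o(\varepsilon\eta N)=-\bigl(\tfrac1{10}-o(1)\bigr)\kappa\varepsilon\eta N.$$
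Here $1+3\gamma\le1.01$. So for large $C$, (15) and (14) give
$$\omega(\mathcal B)\le M-\frac{\kappa\varepsilon\eta M}{14}\le M-\frac{\kappa\varepsilon}{98}\,\omega(\mathcal A).$$
This proves (4), and hence Theorem 2 with $c=\kappa/100$. ∎

## 6. Proof of Theorem 1

Let $\mathcal H$ be the given level or union of levels, and let $M$ be the size of its largest star. It suffices to show that every nonempty intersecting $\mathcal I\subseteq\mathcal H$ with no common vertex has $|\mathcal I|<M$.

Put $g=\lceil C(r^3\log r)^{1/4}\rceil$, and choose an absolute $r_0$ such that $g\le r$ for all $r\ge r_0$. For $r\ge r_0$, the claim follows from Theorem 2 with $\omega=1_{\mathcal H}$, provided $C_0\ge C$.

For $r<r_0$, enlarge $C_0$ so that the hypothesis forces $\mu(\mathcal D)>r^3$. Fix $A\in\mathcal I$, and for each $u\in A$ fix $A_u\in\mathcal I$ avoiding $u$. Every member of $\mathcal I$ contains one of the at most $r^2$ pairs $\{u,u'\}$ with $u\in A$ and $u'\in A_u$. By Lemma 3(b) for $\mathcal D/u$, each such pair lies in at most $rM/\mu(\mathcal D)$ members of $\mathcal H$. Hence $|\mathcal I|\le r^3M/\mu(\mathcal D)<M$. ∎

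## References

1. A. Bonami, Étude des coefficients de Fourier des fonctions de $L^p(G)$, *Ann. Inst. Fourier* 20 (1970), 335–402.
2. P. Borg, Extremal $t$-intersecting sub-families of hereditary families, *J. London Math. Soc.* 79 (2009), 167–185.
3. F. Chang, H. Liu and M. Liu, A proof of Chvátal's conjecture via a sharp correlation inequality, arXiv:2609.19123.
4. D. Ellis, Y. Filmus and E. Friedgut, Chvátal's conjecture: a proof from The Book, arXiv:2609.28404.
5. T. Feder and M. Mihail, Balanced matroids, *Proc. 24th ACM STOC* (1992), 26–38.
6. E. Friedgut, On the measure of intersecting families, uniqueness and stability, *Combinatorica* 28 (2008), 503–528.
7. E. Friedgut, G. Kalai and A. Naor, Boolean functions whose Fourier transform is concentrated on the first two levels, *Adv. Appl. Math.* 29 (2002), 427–437.
8. F. Holroyd and J. Talbot, Graphs with the Erdős–Ko–Rado property, *Discrete Math.* 293 (2005), 165–176.
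9. G. Hurlbert, A survey of the Holroyd–Talbot conjecture, arXiv:2501.16144.
10. P. Keevash, On Kahn's flow conjecture, arXiv:2609.23595.
11. A. Kupavskii, Intersection theorems for uniform subfamilies of hereditary families, arXiv:2311.02246.
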